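# A Liouville-type theorem for mean curvature flow, and flows with an arbitrary closed set of singular times

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that, for every $n\ge7$ and every closed $K\subset\mathbb R$, there is a mean curvature flow of embedded hypersurfaces in the Euclidean unit ball of $\mathbb R^{n+1}$, with smooth boundary and bounded mean curvature, whose singular set is exactly $\{0\}\times K$. The proof depends on a Liouville-type theorem: if $\mathbf C_0$ is a strictly stable, strictly minimizing hypercone with an isolated singularity, then an ancient flow on one side of $\mathbf C_0\times\mathbb R^\ell$, with less than twice its entropy, is static and cylindrical.*

## Introduction

Our main result (Theorem 1.3) determines which sets can occur locally as the set of singular times of a mean curvature flow of hypersurfaces in Euclidean $\mathbb R^{n+1}$, $n\ge7$: every closed set occurs. In particular singular times can accumulate, and the singular set can have fractional dimension.

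The known general results bound the singular set from above [Whi97], [CM16], and for closed flows it is conjectured to have finitely many components [CMP15]. Arbitrary closed singular sets were produced for stable minimal hypersurfaces by Simon [Sim23] (see also [Liu26]), and for mean curvature flow at its first singular time by Tsiamis [Tsi26]. Both constructions perturb the ambient metric. In the flat metric there are flows with an isolated singularity modelled on a minimizing cone [Vel94], [Sto23a], [ADS21], and tangent flows of this kind are studied in [Sto23b], [FH26]. To our knowledge no embedded Euclidean flow with a fractal singular set was known. Our flows have a moving boundary, so they do not decide the conjecture for closed flows. They show that its local version is false.

Simon's construction rests on his Liouville-type theorem [Sim21] for minimal hypersurfaces on one side of a cylindrical cone, later extended by Edelen and Székelyhidi [ES23]. Ours rests on the corresponding theorem for ancient flows (Theorem 1.4). Park [Par26] proved this for mean convex flows, with $\ell=0$, over a range of quadratic cones. We follow the method of [Sim21]. The normalized distance to the cone cannot concentrate at the singular set, and so positivity forces the lowest Jacobi field to dominate it. A geometric Jacobi field, which for us is the mean curvature, is then estimated by that distance. Measuring distance by the Hardt–Simon foliation is taken from [Sze21], [ES23].

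The paper is arranged as follows. The theorems are stated in §1, and §§2, 3 contain preliminaries. In §4 we prove the non-concentration estimate, and in §5 we deduce Theorem 1.4 and a regularity theorem for one-sided flows. In §6 we use the boundary values to steer a smooth flow along the foliation, so that at each time $t$ it is comparable near the vertex to the leaf with a prescribed parameter
$$\varepsilon(t)=\exp\bigl(-N/d(t)^2\bigr).$$
The steering uses Tychonoff-type series as in [MRR14], treated in the Appendix, and an iteration over short time intervals in the spirit of [LR95]. Theorem 1.3 follows in §7 on letting $d$ approach the distance to $K$ near $K$.

## 1. Main Results

Let $\mathbf C_0\subset\mathbb R^{n+1}$ be a nonflat minimal hypercone with smooth link $\Sigma$. Let $\varphi_1>0,\varphi_2,\dots$ be orthonormal eigenfunctions of $-(\Delta_\Sigma+|A_\Sigma|^2)$, with eigenvalues $\lambda_1<\lambda_2\le\cdots$. With $r=|x|$, put
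$$\beta_j=2\sqrt{\bigl(\tfrac{n-2}2\bigr)^2+\lambda_j},\quad \gamma_j=\tfrac12(\beta_j-n+2),\quad \beta=\beta_1,\quad\gamma=\gamma_1<0,\quad \Phi=r^\gamma\varphi_1 .$$
We assume throughout that $\mathbf C_0$ is strictly stable (so $\beta>0$) and strictly minimizing in the sense of [HS85]. Such cones exist for every $n\ge7$, for example the minimal cones over $S^p\times S^q$ with $p,q\ge3$.

Points of $\mathbb R^{n+1}\times\mathbb R^\ell$, $\ell\ge0$, are written $(x,y)$. We let $\mathbf C=\mathbf C_0\times\mathbb R^\ell$, with density $\Theta$, and we call $\{r=0\}$ the axis. Also $B_R$ is the open ball about $0$, and $Q_R=B_R\times(-R^2,0)$.

By [HS85, Theorems 2.1, 3.2], each side of $\mathbf C_0$ is foliated by the dilations of a smooth, connected, star-shaped minimizing hypersurface. Taking products with $\mathbb R^\ell$, we label the leaves $S_s$, $s\in\mathbb R$, with $S_0=\mathbf C$, as follows. For $r\ge C|s|^{1/(1-\gamma)}$ the leaf $S_s$ is the normal graph over $\mathbf C$ of a function $\psi_s$ with
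$$|\psi_s-s\Phi|\le C|s|^{1+\delta}r^{-\kappa}\Phi,\qquad \delta=\kappa/(1-\gamma),\tag{1.1}$$
and with the corresponding bounds on derivatives. Here $\kappa>0$ is fixed, and we may take $\kappa\le\frac12\min\{1,\beta\}$. Define $\Lambda=\Lambda(x)$ by $\Lambda=s$ on $S_s$. Then $\Lambda$ is continuous and homogeneous of degree $1-\gamma$. It is smooth off $\mathbf C$, where
$$C^{-1}r^{-\gamma}\le|D\Lambda|\le Cr^{-\gamma}.\tag{1.2}$$
For $s\neq0$, the function $\phi=1/|D\Lambda|$ is a positive Jacobi field on $S_s$.

By a *flow* we mean a unit-regular integral Brakke flow of hypersurfaces. Unit-regular means that the flow is smooth in a full space-time neighborhood of each point of Gaussian density one. We use the same symbol $\mathcal M$ for a flow and its space-time support.

**1.3 Theorem.** *Let $K\subset\mathbb R$ be closed, and let $\eta>0$ and $m\in\mathbb N$. There is a flow $\{M_t\}_{t\in\mathbb R}$ in the Euclidean ball $B_1\subset\mathbb R^{n+1}$, which is a limit of smooth embedded flows, with the following properties.*

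*(i) For $t\in K$ we have $M_t=\mathbf C_0\cap B_1$, and the tangent flow at $(0,t)$ is the static cone $\mathbf C_0$ with multiplicity one.*

*(ii) Away from $\{0\}\times K$ the flow is smooth and embedded, up to $\partial B_1$. The boundaries $\partial M_t$ form a smooth isotopy of $\Sigma$, within $\eta$ of the constant isotopy in $C^m$.*

*(iii) At regular points $|H|\le\eta\exp(-\operatorname{dist}(t,K)^{-2})$.*

*In particular the singular set is exactly $\{0\}\times K$.*

**Remark.** If $K$ is bounded below, the flow issues from a smooth compact hypersurface with boundary. Taking Cantor sets $K$, and products with Euclidean factors, one obtains flows in domains of $\mathbb R^{n+1}$ whose singular sets have any prescribed parabolic Hausdorff dimension in $[0,n-5]$.

Recall that the entropy of a measure is the supremum of its Gaussian areas over all centers and scales.

**1.4 Theorem (Liouville-type theorem).** *Let $\mathcal M$ be a nonzero flow in $\mathbb R^{n+1+\ell}\times(-\infty,0)$ whose time slices have entropy at most $\Theta_1<2\Theta$. If $\Lambda\ge0$ on $\mathcal M$, then $\mathcal M$ is the static flow $S_s$, with multiplicity one, for some $s\ge0$.*

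For static flows this is the theorem of [ES23]. No smoothness, symmetry or sign of the mean curvature is assumed.

## 2. Preliminaries concerning $\mathcal M$

Fix $\Theta_1\in(\Theta,2\Theta)$. We call a flow in an open set *admissible* if each time slice has entropy at most $\Theta_1$. Unless otherwise stated, constants depend only on $\mathbf C$ and $\Theta_1$. We use three standard facts [Bra78], [Ilm94], [Whi05], [SW20].

* *Compactness.* A sequence of admissible flows subconverges to an admissible flow. After the initial time, the supports converge locally to the closure of the support of the limit.
* *Local regularity.* Where the limit is smooth with multiplicity one, the convergence is smooth, uniformly up to the final time.
* *Avoidance.* A flow cannot have a first interior contact from below with a smooth family of hypersurfaces whose upward normal velocity strictly exceeds its mean curvature.

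The *regularity scale* at a point of $\mathcal M$ is the supremum of those $\varrho$ for which, in the backward parabolic cylinder of radius $\varrho$ at that point, $\mathcal M$ is a single smooth graph with slope at most $1$ and $|A|\le1/\varrho$.

**2.1 Lemma.** *Let $\mathcal M_k$ be admissible flows in $Q_{R_k}$, $R_k\to R\le\infty$, which meet a fixed compact subset of $B_R\times(-R^2,0]$. Suppose that $\Lambda\to s$ on $\mathcal M_k$, uniformly on such compact subsets, and that $s=0$ if $R<\infty$. Then $\mathcal M_k$ converges to the static flow $S_s$ with multiplicity one, smoothly away from $\operatorname{sing}S_s$.*

**Proof.** Any limit is nonzero and supported in $S_s$, whose regular part is connected. Almost every time slice is an integral varifold with perpendicular mean curvature in $L^2_{\rm loc}$. By the constancy theorem it is $S_s$ with a constant integer multiplicity $q(t)$. This varifold has entropy $q(t)\Theta$, so $q\le1$. By Brakke's inequality $q$ is nonincreasing, and by unit-regularity it cannot drop from $1$ to $0$. Hence $q\equiv1$, and local regularity applies. $\square$

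We call a normal graph over a domain of $\mathbf C$ *small* if its graph function satisfies $r^{-1}|v|+|\nabla v|+r|\nabla^2v|\le\eta_*$, for a fixed small $\eta_*$. On a small graph we do not distinguish between the value of $r$ at a point and at its base point. If the graph moves by mean curvature, then $v$ satisfies a uniformly parabolic equation to which the Schauder estimates apply. With $\mathcal L$ the Jacobi operator,
$$|v_t-\mathcal L_{\mathbf C}v|\le Cr^{-3}\bigl(|v|+r|\nabla v|+r^2|\nabla^2v|\bigr)^2.\tag{2.2}$$

**2.3 Lemma.** *There are $\eta_0,J_0>0$ with the following property. Let $\mathcal M$ be admissible in $Q_1$ and meet $Q_{1/2}$, and suppose $|\Lambda|\le\varepsilon\le\eta_0$ on $\mathcal M$. Then:*

*(i) $\mathcal M$ is a small graph in $Q_{15/16}\cap\{r\ge1/200\}$.*

*(ii) With $\sigma=\varepsilon^{1/(1-\gamma)}$, $\mathcal M$ is a small graph in $Q_{7/8}\cap\{r\ge J_0\sigma\}$, and there*
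$$|v|+r|\nabla v|+r^2|\nabla^2v|\le C\varepsilon r^\gamma,\qquad|\Lambda-v/\Phi|\le C\varepsilon(\sigma/r)^\kappa .$$

**Proof.** Part (i) follows from 2.1 by contradiction. For (ii), apply (i), rescaled, in the cylinders of radii $\varrho=2^{-5},2^{-6},\dots$ centered at points of the axis. Each application shows that $\mathcal M$ meets the inner half of the next cylinder. So the process continues as long as $\varepsilon\le\eta_0\varrho^{1-\gamma}$. The estimates follow from 1.1 and the Schauder estimates. $\square$

## 3. Preliminaries concerning the linearized equation on $\mathbf C$

Let $\mathcal Dh=\Phi^{-1}\mathcal L_{\mathbf C}(\Phi h)$. This operator has no zeroth order term. On functions of $(r,y)$ it is the $\beta$-Laplacian $\partial_r^2+(1+\beta)r^{-1}\partial_r+\Delta_y$ of [Sim21]. In particular
$$\mathcal Dr^{-a}=-a(\beta-a)r^{-a-2},\tag{3.1}$$
so $r^{-a}$ is a strict supersolution for $0<a<\beta$.

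**3.2 Lemma.** *Let $u$ be smooth on the subset $\{r_1\le r\le r_0,\ |y-y_1|\le\varrho,\ t_1-\varrho^2\le t\le t_1\}$ of $\mathbf C\times\mathbb R$. Suppose that $u\le1$, that $u\le0$ on $\{r=r_0\}$, and that $u_t-\mathcal Du\le r^{-2}(r_1/r)^\kappa$. Then*
$$u\le C(r_1/r)^\kappa+Cr_0^2/\varrho^2\quad\text{at }(y,t)=(y_1,t_1).$$

**Proof.** The function
$$\Xi=t_1-t+|y-y_1|^2+\frac{1+2\ell}{2(2+\beta)}(r_0^2-r^2)$$
is nonnegative and satisfies $\Xi_t=\mathcal D\Xi$. By 3.1 and the maximum principle, $u\le C(r_1/r)^\kappa+\varrho^{-2}\Xi$. $\square$

**3.3 Corollary.** *A bounded solution of $h_t=\mathcal Dh$ in $Q_R$ extends continuously to the axis and to $t=0$. If $h\ge0$ and $h\not\equiv0$, then $h>0$ at the space-time origin.*

**Proof.** Fix a regular point $X_*$ of $\mathbf C\cap B_{1/2}$ at time $-3/4$, and let $h\ge0$ be a solution in $Q_1$. For fixed $r_0$, the Harnack inequality gives $h\ge c\,h(X_*)$ in $Q_{3/4}\cap\{r\ge r_0\}$. Assuming $h(X_*)>0$, apply 3.2 to $1-h/(c\,h(X_*))$, with $\varrho=1/4$, $r_0$ small and $r_1\downarrow0$. This gives
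$$\inf_{Q_{1/4}}h\ge\tfrac12c\,h(X_*).\tag{1}$$
Applied to $h-\inf h$ and $\sup h-h$, at all small scales about points of the axis, (1) gives geometric decay of the oscillation, and hence continuity. If $h\ge0$ and $h\not\equiv0$, the strong maximum principle gives $h>0$ at all regular points for $t$ near $0$. Then (1), at a small scale, gives the last assertion. $\square$

## 4. Non-concentration at the axis

The first lemma shows that the values of $\Lambda$ in a long tube are determined by its values near the wall of the tube.

**4.1 Lemma.** *Given $s\in\mathbb R$, $\eta>0$ and $0<R_1<R_2$, there is $T$ with the following property. If $\mathcal M$ is a flow in $Q_T$ and $\Lambda\le s$ on $\mathcal M\cap\{R_1\le r\le R_2\}$, then $\Lambda\le s+\eta$ on $\mathcal M\cap\{r\le R_2,\ |y|\le1,\ t\ge-1\}$. The same holds with $-\Lambda$ in place of $\Lambda$.*

**Proof.** Call a level $a$ *attainable* if the conclusion holds, for some $T$, with $a$ in place of $s+\eta$. By translation in $(y,t)$, the bound $\Lambda\le a$ then holds on any given bounded range of $(y,t)$, once $T$ is large. The level $\max_{r\le R_2}\Lambda$ is attainable. Let $s_*$ be the infimum of the attainable levels, and suppose that $s_*>s$.

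*Case 1: $s_*\ne0$.* Take a compact smooth domain in the cross-section of $S_{s_*}$ whose interior contains the part with $r\le2R_2$. Let $\phi_1>0$ be the first Dirichlet eigenfunction of $-\mathcal L$ on this domain. Its eigenvalue $\xi$ is positive, because $\phi$ is a positive Jacobi field. For small $\omega>0$, the function
$$p=b\,\phi_1(1+\omega|y|^2)e^{-\xi(t+T_1)/2}$$
satisfies $p_t-\mathcal Lp>0$. Choose $b$, then $T_1$, then $Y$, so that on $\{r\le\frac32R_2\}$:

* $p\ge3\phi$ when $t=-T_1$;
* $p\le\phi/2$ when $|y|\le1$ and $t\ge-1$;
* $p\ge3\phi$ when $|y|=Y$ and $t\le0$.

For small $\theta>0$, the normal graph of $\theta(p-\phi)$ over $S_{s_*}$ is a strict upper barrier in $\{r\le R_2,\ |y|\le Y,\ -T_1\le t\le0\}$. On this graph
$$\Lambda=s_*+\theta(p/\phi-1)+O(\theta^2).$$
Take $\theta$ so small that also $s<s_*-2\theta$. The level $s_*+\theta$ is attainable, so for large $T$ the flow lies strictly below the barrier on the parabolic boundary. By avoidance it lies below the barrier throughout. Hence $s_*-\theta/3$ is attainable, a contradiction.

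Case 1 shows in particular that $s_*\le\max\{s,0\}$ for every choice of $s,R_1,R_2$.

*Case 2: $s<s_*=0$.* Choose $z_0>0$ so small that, for all $z\in\mathbb R^{n+1}$ with $|z|\le z_0$, the translate $\mathcal M-z$ satisfies $\Lambda\le s/2$ on $\{R_1+z_0\le r\le R_2-z_0\}$. Apply the preceding observation to these translates. For any $\eta'>0$ and large $T$ we obtain
$$\max_{|z|\le z_0}\Lambda(x-z)\le\eta'\quad\text{on }\mathcal M\cap\{r\le R_1,\ |y|\le1,\ t\ge-1\}.$$
The left side is a continuous function of $x$, and it is positive on $\{\Lambda\ge0\}$. So for small $\eta'$ it exceeds $\eta'$ on $\{\Lambda\ge-\eta',\ r\le R_1\}$. Thus the negative level $\max\{s,-\eta'\}$ is attainable, again a contradiction. $\square$

We can now show that the normalized distance converges uniformly, right up to the axis.

**4.2 Lemma.** *Let $\mathcal M_k$ be admissible flows in $Q_1$ which meet $Q_{1/2}$, with $|\Lambda|\le\varepsilon_k\to0$ on $\mathcal M_k$. After passing to a subsequence, there is a bounded solution $h$ of $h_t=\mathcal Dh$ in $Q_{7/8}$, extended as in 3.3, such that*
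$$\Lambda(X_k)/\varepsilon_k\to h(X)\quad\text{whenever }X_k\in\mathcal M_k\cap Q_{3/4}\text{ and }X_k\to X.$$

**Proof.** Let $v_k,\sigma_k$ be as in 2.3(ii), and put $u_k=v_k/(\varepsilon_k\Phi)$. For $r\ge J_0\sigma_k$, 2.2 and 2.3 give
$$|u_k|\le C,\qquad|\partial_tu_k-\mathcal Du_k|\le Cr^{-2}(\sigma_k/r)^{1-\gamma},\qquad|\Lambda/\varepsilon_k-u_k|\le C(\sigma_k/r)^\kappa.$$
So a subsequence of $u_k$ converges smoothly away from the axis to a bounded solution $h$. This proves the claim when $X$ is not on the axis.

Let $X$ be on the axis, and let $\eta>0$. Choose $\varrho$ so that $|h-h(X)|\le\eta$ within parabolic distance $4\varrho$ of $X$, and then choose $r_0\ll\varrho$. For large $k$, apply 3.2 with $r_1=J_0\sigma_k$ to small fixed multiples of $\pm(u_k-h(X))-2\eta$. We obtain $J$, independent of $k$, such that
$$|\Lambda/\varepsilon_k-h(X)|\le4\eta\quad\text{on }\mathcal M_k\cap\{J\sigma_k\le r\le r_0\},$$
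for all $(y,t)$ in a fixed neighborhood of $X$.

Now dilate by $1/\sigma_k$ about the axis. This turns $\Lambda/\varepsilon_k$ into $\Lambda$, and the fixed neighborhood into an arbitrarily long tube. Lemma 4.1, with $R_1=J$ and $R_2=2J$, gives $|\Lambda/\varepsilon_k-h(X)|\le5\eta$ also for $r\le J\sigma_k$, near $X$, when $k$ is large. $\square$

**4.3 Corollary.** *Let $\ell=0$. There is $\eta_1\in(0,\frac14)$ with the following property. Let $0<s\le\eta_1$, and let $\mathcal M$ be admissible in $Q_1$ and meet $Q_{1/2}$. Suppose that $|\Lambda|\le\eta_1$ on $\mathcal M$, and that $|\Lambda-s|\le\eta_1s$ on $\mathcal M\cap\{r\ge\frac12\}$. Then*
$$\sup_{\mathcal M\cap Q_{1/2}}|\Lambda-s|\le\tfrac14\max\Bigl\{s,\ \sup_{\mathcal M}|\Lambda-s|\Bigr\}.$$

**Proof.** Otherwise take counterexamples $\mathcal M_k,s_k$ with $\eta_1=1/k$. Apply 4.2 with $\varepsilon_k$ equal to twice the maximum on the right. We may assume that $s_k/\varepsilon_k\to s_\infty$. Then $h=s_\infty$ in $Q_{3/4}\cap\{r>\frac12\}$, and hence in all of $Q_{3/4}$ by analyticity in the space variables. So the left side is $o(\varepsilon_k)$, a contradiction. $\square$

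## 5. Proof of Theorem 1.4

By Huisken's monotonicity formula, any tangent flow of $\mathcal M$ at $-\infty$ is generated by a nonzero integral varifold $Z$ which is stationary for the Gaussian area. This varifold is supported in $\{\Lambda\ge0\}$ and has entropy at most $\Theta_1$.

We claim that $Z=\mathbf C$. The supports of two such stationary varifolds always intersect [CCMS24, Appendix C]. By Ilmanen's maximum principle [Ilm96], the intersection cannot have zero $(n+\ell-2)$-dimensional measure. So $\operatorname{spt}Z$ meets the regular part of $\mathbf C$, and by the Solomon–White maximum principle [SolW89] it contains $\mathbf C$. Then $Z-\mathbf C$ is again an integral varifold which is stationary for the Gaussian area and supported in $\{\Lambda\ge0\}$. If it were nonzero, the same argument would give $Z\ge2\mathbf C$, contrary to $\Theta_1<2\Theta$.

Consequently
$$E(R):=\sup_{\mathcal M\cap Q_R}\Lambda=o(R^{1-\gamma})\quad\text{as }R\to\infty .$$
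If $E\equiv0$, then $\mathcal M$ is the static cone by 2.1. Otherwise this growth bound gives a sequence $R_k\to\infty$ with
$$0<E(R_k)\le2^{2-\gamma}E(R_k/2).$$
Apply 4.2 to the dilations of $\mathcal M$ by $1/R_k$, with $\varepsilon_k=R_k^{\gamma-1}E(R_k)$. The limit $h$ is nonnegative, and $\sup_{Q_{1/2}}h\ge2^{\gamma-2}$. By 3.3, $h(0)>0$.

Under these dilations every fixed point $X\in\mathcal M$ tends to the space-time origin. Therefore
$$\Lambda(X)/E(R_k)\to h(0)>0\quad\text{for every }X\in\mathcal M .$$
It follows that $\Lambda$ is a positive constant $s$ on $\mathcal M$, and 2.1 shows that $\mathcal M$ is the static flow $S_s$. $\square$

From now on $\ell=0$. We shall use Theorem 1.4 in the following form.

**5.1 Corollary.** *There is $J_1>2$ with the following property. Let $\mathcal M$ be a smooth admissible flow in $B_{J_1}\times(-J_1^2,0]$ with $\Lambda\ge0$, and let $X=(x,0)\in\mathcal M$ with $|x|=1$. Then:*

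*(i) the regularity scale at $X$ is at least $1/J_1$;*

*(ii) $|H(X)|\le\frac12\sup_{\mathcal M}r^{\kappa-\gamma}|H|$.*

**Proof.** Take counterexamples $\mathcal M_k$ with $J_1=k$. By 1.4, a subsequence converges to a static flow $S_s$ with multiplicity one, smoothly away from the vertex. So (i) holds for large $k$.

The mean curvature satisfies $H_t=\Delta H+|A|^2H$. If (ii) fails, then the functions $H/\sup(r^{\kappa-\gamma}|H|)$ subconverge to a nonzero solution of $w_t=\mathcal Lw$ on $S_s\times(-\infty,0]$ with $|w|\le r^{\gamma-\kappa}$. For large $J$, let $D=S_s\cap\{1/J\le r\le J\}$. On $\partial D$, $|w|$ is bounded by the time-independent supersolution
$$P=CJ^{-\kappa}\phi\quad(s>0),\qquad P=C\bigl(J^{-\kappa}+J^{-\kappa/2}r^{-3\kappa/2}\bigr)\Phi\quad(s=0).$$
Take $\phi_1,\xi$ as in 4.1, for a domain containing $D$ in its interior. For every $T$, the maximum principle gives
$$|w|\le P+C(J)e^{-\xi(t+T)}\phi_1\quad\text{on }D\times[-T,0].$$
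Letting $T\to\infty$ and then $J\to\infty$ gives $w=0$, a contradiction. $\square$

## 6. Smooth flows which follow the foliation

We take $\Theta_1=\frac32\Theta$ and $\mu=\delta/100$. The flows in this section are compact, with boundary equal to the normal graph over $\Sigma$ of a function $g(\omega,t)$. We write $\|g\|(t)$ for the sum of the suprema, at time $t$, of the space-time derivatives of $g$ of order at most four.

**6.1 Proposition.** *For all sufficiently large $N$ (depending only on $\mathbf C$) the following holds. Let $d:\mathbb R\to(0,1]$ be $1$-Lipschitz and, for some $t_0$, constant for $t\le t_0$ and at most $(1+|t|)^{-1}$ for $t\ge t_0$. Put $\varepsilon(t)=\exp(-N/d(t)^2)$. Then there is a smooth embedded mean curvature flow $\{M_t\}_{t\in\mathbb R}$, admissible in $B_{3/4}$, such that:*

*(i) $|\Lambda|\le\varepsilon(t)^{1-5\mu}$ on $M_t$, and $\|g\|(t)\le\varepsilon(t)^{1-5\mu}$;*

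*(ii) outside $B_{1/2}$, $M_t$ is a small graph over a domain in $\mathbf C\cap\bar B_1$, with boundary values $g$;*

*(iii) $r\ge\varepsilon(t)^2$ on $M_t$, and the regularity scale is at least $cr$ in $B_{5/8}$, where $c=c(\mathbf C)>0$;*

*(iv) $|H|\le\varepsilon(t)^{\delta/2}$ on $M_t$.*

**Proof.** Define
$$\tau_j=\mu\,d(t_j)/4,\qquad t_{j+1}=t_j+\tau_j,\qquad\varepsilon_j=\varepsilon(t_j),$$
so that $t_j\to\infty$. We show by induction that the flow can be defined for $t\le t_j$, with (i)–(iv), in such a way that for $t_j-\tau_j/10\le t\le t_j$
$$g=\psi_{\varepsilon_j}|_\Sigma,\qquad|\Lambda-\varepsilon_j|\le\varepsilon_j\min\bigl\{\tfrac14,\ \varepsilon_j^{\delta/2}r^{-\kappa}\bigr\}\ \text{ on }M_t.\tag{1}$$
For $t\le t_0$ we take the static leaf $S_{\varepsilon_0}$, truncated along its graph over $\Sigma$.

For the inductive step, translate time so that $t_j=0$, and write $\tau=\tau_j$, $\varepsilon=\varepsilon_j$, $\varepsilon'=\varepsilon_{j+1}$. Below, $o(1)$ denotes a quantity which tends to zero as $N\to\infty$, uniformly in $j$ and $d$. Since $d$ is $1$-Lipschitz and $\log(1/\varepsilon)=N\mu^2/(16\tau^2)$, we have
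$$\varepsilon^{1+\mu}\le\varepsilon(t)\le\varepsilon^{1-\mu}\ \text{ for }|t|\le\tau,\qquad\exp(C/\tau^2)\le\varepsilon^{-\mu},\tag{2}$$
the latter for any fixed $C$ once $N$ is large. Put
$$E=\varepsilon^{1-6\mu},\qquad\sigma=E^{1/(1-\gamma)},\qquad\rho=\varepsilon^{2\mu}.$$
Then $\sigma^\kappa=E^\delta$, $\sigma=o(\rho)$, and $\rho^2\log(1/\varepsilon)=o(\tau)$.

*Step 1: the graphical region.* Suppose that the flow is smooth and embedded and satisfies (i) and (ii) for $t<T$, where $0\le T\le\tau$. By (2), $|\Lambda|\le E$ and $\|g\|\le E$ for $-\tau\le t<T$.

We first check admissibility. By the first variation formula, the area of $M_t$ grows at a rate at most $C\sup|g_t|$. This rate is zero before the starting time, and by (i) and the decay of $d$ its integral is $o(1)$. So
$$|M_t|\le|\mathbf C\cap B_1|+o(1).$$
On the other hand, $M_t$ lies within $o(1)$ of $\mathbf C$. By (ii), the nearest point projection of $M_t$ has degree one over $\mathbf C\cap\{a<r<1\}$, for each fixed $a>0$ and large $N$. Hence the area measure of $M_t$ tends weakly to that of $\mathbf C\cap B_1$ as $N\to\infty$, uniformly in $t$.

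Thus the Gaussian areas at scales above any fixed scale are at most $\Theta+o(1)$. For centers in $\bar B_{3/4}$, the localized monotonicity formula [Eck04] carries this bound to all smaller scales, with arbitrarily small loss. So the flow is admissible in $B_{3/4}$.

Next let $-3\tau/4\le t<T$ and $J_0\sigma\le\varrho\le3/4$, where we may assume $\eta_0J_0^{1-\gamma}\ge1$. We claim that $|\Lambda|\le\eta_0\varrho^{1-\gamma}$ during $[t-\varrho^2,t]$. If $t-\varrho^2\ge-\tau$, this follows from $|\Lambda|\le E$. Otherwise $\varrho^2\ge\tau/4$, so $d\le C\varrho^2$ on this interval, and (i) gives $|\Lambda|\le\exp(-N/(C\varrho^4))$, which suffices.

Iterating 2.3(i), we conclude that $M_t$ is a small graph for $r\ge J_0\sigma/100$, with $|v|\le CEr^\gamma$. Now use the interior and boundary Schauder estimates on cylinders of radius $c\min\{r,\sqrt\tau\}$. For $-\tau/2\le t<T$ and $r\ge J_0\sigma$ they give
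$$|v|+r|\nabla v|+r^2|\nabla^2v|+r^2|v_t|\le C\tau^{-1}Er^\gamma.\tag{3}$$
In particular, the smallness required in (ii) holds with room to spare.

*Step 2: choice of the boundary values.* At time $0$ put $W_0=\zeta\,(v-\psi_\varepsilon)$. Here $\zeta$ is a cutoff function equal to $0$ for $r\le J_0\sigma$ and to $1$ for $r\ge2J_0\sigma$. By (1) and 1.2, $W_0=0$ on $\Sigma$, and
$$|W_0|\le C\varepsilon\min\{1,\varepsilon^{\delta/2}r^{-\kappa}\}\Phi,\qquad\|W_0\|_{L^2}\le C\varepsilon^{1+\delta/2}.$$
Let $\chi,f,V_1,W$ be given by Lemma A.1, with $a=\varepsilon$ and $a'=\varepsilon'$. Then $V=V_1+W$ solves $V_t=\mathcal L_{\mathbf C}V$, and $V=\varepsilon'\Phi$ for $t\ge2\tau/3$. By A.1, 3.1 and (2),
$$|V|\le CE\Phi,\qquad f\ge\varepsilon^{1+\mu},\qquad|V/\Phi-f|\le r^2\varepsilon^{1-2\mu}+C\varepsilon^{1+\delta/2}(r^{-\kappa}+\varepsilon^{-\mu}).\tag{4}$$
On $\Sigma\times[0,\tau]$ we prescribe
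$$g=V+\chi(\psi_\varepsilon-\varepsilon\Phi)+(1-\chi)(\psi_{\varepsilon'}-\varepsilon'\Phi).$$
This is a smooth continuation of the earlier boundary values. It equals $\psi_{\varepsilon'}$ for $t\ge2\tau/3$, and $\|g\|\le C\varepsilon^{1-2\mu}$.

Continue the flow with these boundary values. Let $T\le\tau$ be maximal such that it is smooth and embedded and satisfies (ii) for $t<T$. Comparison with the static leaves gives $|\Lambda|\le C\varepsilon^{1-2\mu}$ for $0\le t<T$. By (2) this implies (i), so Step 1 applies.

*Step 3: comparison with the linear solution.* On $\{J_0\sigma\le r\le1\}\times[0,T)$, 2.2 and (3) give
$$|(\partial_t-\mathcal L_{\mathbf C})(v-V)|\le C\tau^{-2}E^2r^{2\gamma-3}\le C\tau^{-2}E^{1+\delta}r^{-\kappa-2}\Phi .$$
On the parabolic boundary we have $|v-V|\le CE^{1+\delta}r^{-\kappa}\Phi$. Where $r\le2J_0\sigma$, this follows from $|v|+|V|\le CE\Phi$ and $\sigma^\kappa=E^\delta$. Elsewhere it follows from 1.1 and the definitions of $W_0$ and $g$. By 3.1 and the maximum principle,
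$$|v-V|\le C\tau^{-2}E^{1+\delta}r^{-\kappa}\Phi .$$
Using 1.1, (2) and $\mu=\delta/100$, we conclude that
$$|\Lambda-V/\Phi|\le\varepsilon^{1+4\delta/5}r^{-\kappa}\quad\text{for }r\ge J_0\sigma,\ 0\le t<T.\tag{5}$$

*Step 4: the flow stays smooth.* By (4) and (5), $|\Lambda-f|=o(\varepsilon^{1+\mu})$ on $M_t\cap\partial B_\rho$ for $0\le t<T$. Together with (1), comparison with a static leaf in $B_\rho$ gives
$$\Lambda\ge\tfrac12\varepsilon^{1+\mu}\quad\text{on }M_t\cap B_\rho,\quad-\tau/10\le t<T.$$
Hence, for these times,
$$r\ge c\,\varepsilon^{(1+\mu)/(1-\gamma)}\ge\varepsilon(t)^2\quad\text{on }M_t.\tag{6}$$
In particular the flow lies on one side of $\mathbf C$ in $B_\rho$. So for $t\ge-\tau/20$, Corollary 5.1, rescaled by $r$, applies at every point with $r\le\rho/J_1$. All other points lie in the graphical region of Step 1. This proves (iii) for $t<T$.

By (iii), (3) and (6), the flow extends smoothly, as an embedded flow, to time $T$, and (ii) holds there with room to spare. Therefore $T=\tau$.

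*Step 5: return to a leaf.* For $t\ge2\tau/3$, (5) gives
$$|\Lambda-\varepsilon'|\le\varepsilon^{1+4\delta/5}r^{-\kappa}\le(\varepsilon')^{1+\delta/2}r^{-\kappa}.\tag{7}$$
This also holds for $r\le J_0\sigma$, because there $|\Lambda-\varepsilon'|\le2E\le CE^{1+\delta}r^{-\kappa}$.

By (7), $|\Lambda-\varepsilon'|=o(\varepsilon')$ for $r\ge\rho/2$. Also $E\rho^{\gamma-1}=o(1)$. So 4.3, rescaled by $\rho$, applies with $s=\varepsilon'$. Apply it repeatedly, giving up a time interval of length $\rho^2$ at each application. Each application divides the bound for $|\Lambda-\varepsilon'|$ by $4$, until that bound reaches $\varepsilon'/4$. At most $C\log(1/\varepsilon)$ applications are needed. Since $\rho^2\log(1/\varepsilon)=o(\tau)$, we obtain $|\Lambda-\varepsilon'|\le\varepsilon'/4$ for $t\ge5\tau/6$. With (7), this is (1) for $j+1$.

*Step 6: the mean curvature.* Let $F(t)=\sup_{M_t}r^{\kappa-\gamma}|H|$. At points with $r\ge\rho/J_1$, (3) gives
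$$r^{\kappa-\gamma}|H|\le C\tau^{-1}E\rho^{-2}\le\varepsilon^{1-11\mu}.$$
At the remaining points we use 5.1(ii). Thus
$$F(t)\le\max\Bigl\{\varepsilon^{1-11\mu},\ \tfrac12\sup_{[t-\rho^2,t]}F\Bigr\}\quad\text{for }-\tau/20\le t\le\tau .$$
By (iii) and (3), $F\le C\varepsilon^{-3}$ on $[-\tau/10,\tau]$. Iterating $C\log(1/\varepsilon)$ times, we obtain $F\le\varepsilon^{1-11\mu}$ on $[0,\tau]$.

Since $\kappa\le\frac12$, we have $(\kappa-\gamma)/(1-\gamma)\le1-\delta$. Hence by (6)
$$|H|\le C\varepsilon^{1-11\mu-(1+\mu)(1-\delta)}\le C\varepsilon^{\delta-12\mu}\le\varepsilon(t)^{\delta/2}.$$
This proves (iv) and completes the induction. $\square$

## 7. Proof of Theorem 1.3

By scaling, it suffices to construct the flow in $B_{1/2}$. Fix $N$ large. For $k=1,2,\dots$ let
$$d_k(t)=\min\bigl\{(1+|t|)^{-1},\ \operatorname{dist}(t,K)+1/k\bigr\}\quad\text{for }t\ge-k,$$
and extend $d_k$ as a constant for $t\le-k$. Let $\mathcal M_k$ be the flow given by 6.1 with $d=d_k$. A subsequence converges in $B_{3/4}\times\mathbb R$ to an admissible flow $\mathcal M=\{M_t\}$.

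By 6.1(iii), the regularity scale of $\mathcal M_k$ in $B_{5/8}$ is at least $c\max\{r,\varepsilon_k(t)^2\}$, where $\varepsilon_k(t)=\exp(-N/d_k(t)^2)$. This is bounded below, uniformly in $k$, on each compact set disjoint from $\{0\}\times K$. So away from $\{0\}\times K$ the convergence is smooth, and $\mathcal M$ is smooth and embedded there.

Let $d=\lim d_k$. Then $d\le\min\{1,\operatorname{dist}(\cdot,K)\}$, and 6.1(i), (iv) give
$$|\Lambda|\le\exp\bigl(-N/(2d(t)^2)\bigr),\qquad|H|\le\exp\bigl(-N\delta/(2d(t)^2)\bigr),\tag{7.1}$$
where the right sides are interpreted as $0$ for $t\in K$. For large $N$, the second bound gives 1.3(iii). By the first bound, 2.3 and interior estimates, $\mathcal M$ is a graph over $\mathbf C$ near $\partial B_{1/2}$, with $C^{m+1}$ norm tending to zero as $N\to\infty$. This gives 1.3(ii).

Finally, let $t\in K$. By 7.1, the hypothesis of 2.3(i) holds in every small cylinder centered at $(0,t)$, after rescaling. So $M_t$ is a graph over the whole regular part of $\mathbf C\cap B_{1/2}$, and the graph function is zero. Thus $M_t=\mathbf C\cap B_{1/2}$, and $(0,t)$ is a singular point. Again by 7.1, $\Lambda\to0$ locally uniformly on the parabolic dilations of $\mathcal M$ about $(0,t)$. By 2.1, the tangent flow there is the static cone with multiplicity one. This proves 1.3(i). $\square$

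## Appendix: Boundary control of the linearized equation

Here $\ell=0$, and "solution" means a solution of $V_t=\mathcal L_{\mathbf C}V$ on $(\mathbf C\cap\bar B_1)\setminus\{0\}$, for $0<t\le\tau$.

**A.1 Lemma.** *Let $0<\tau\le1$ and $a,a'>0$. Let $W_0$ be continuous, and zero on $\Sigma$ and near the vertex. Put $\Gamma=\exp(C/\tau^2)$, with $C=C(\mathbf C)$ large. Then there are solutions $V_1,W$, and a smooth function $\chi:\mathbb R\to[0,1]$ with $\|\chi\|_{C^4}\le\Gamma$, equal to $1$ for $t\le\tau/3$ and to $0$ for $t\ge2\tau/3$, such that the following hold with $f=\chi a+(1-\chi)a'$.*

*(i) $V_1=f\Phi$ for $t\notin(\tau/3,2\tau/3)$, and $|V_1/\Phi-f|\le\Gamma\max\{a,a'\}\,r^2$.*

*(ii) For $t\le\tau/3$, $W$ has initial values $W_0$ and vanishes on $\Sigma$. For these times, $|W|$ is bounded by any positive time-independent supersolution which bounds $|W_0|$.*

*(iii) $|W|\le\Gamma\|W_0\|_{L^2}\Phi$ for $t\ge\tau/3$, and $W=0$ for $t\ge2\tau/3$.*

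*(iv) $V_1+W$ is smooth on $\Sigma\times[0,\tau]$, with $C^4$ norm at most $\Gamma(\max\{a,a'\}+\|W_0\|_{L^2})$.*

**Proof.** Take $\chi(t)=\chi_0(t/\tau)$, where $\chi_0$ is a fixed cutoff function of Gevrey class $3/2$, so that
$$|\chi^{(k)}|\le(C/\tau)^k(k!)^{3/2}.$$
For a function $F(t)$, define
$$\mathcal S_jF=r^{\gamma_j}\varphi_j\sum_{k\ge0}\frac{F^{(k)}(t)\,r^{2k}}{c_{jk}},\qquad c_{jk}=\prod_{i=1}^k2i(2i+\beta_j)\ge4^k(k!)^2 .$$
This is the parabolic counterpart of the $\beta$-harmonic expansions of [Sim21]. Since
$$\mathcal L_{\mathbf C}(r^{\gamma_j+2k}\varphi_j)=2k(2k+\beta_j)\,r^{\gamma_j+2k-2}\varphi_j,$$
the series formally satisfies the equation. Suppose that $|F^{(k)}|\le b\,(C/\tau)^k(k!)^{3/2}$. For each fixed $m$,
$$\sum_k(k+1)^m(C/\tau)^k(k!)^{-1/2}\le\exp(C'/\tau^2).$$
So the sum over $k$ converges with all its derivatives, and its derivatives of order at most four are bounded by $b\exp(C'/\tau^2)$ for $r\le1$. Taking $V_1=\mathcal S_1f$ gives (i), and the part of (iv) concerning $V_1$.

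For $t\le\tau/3$, let $W$ be the evolution of $W_0$ under the Friedrichs extension of $\mathcal L_{\mathbf C}$ on $\mathbf C\cap B_1$. It is the limit, as $r_1\downarrow0$, of the solutions with zero Dirichlet data on $\{r_1<r<1\}$. Hence (ii) follows from the maximum principle.

By Fourier–Bessel expansion, $W=\sum_ia_ie^{-\xi_it}\Psi_i$, where $|a_i|\le\|W_0\|_{L^2}$ and the $\Psi_i$ are orthonormal eigenfunctions. Each of these has the form
$$e^{-\xi_it}\Psi_i=b_i\,\mathcal S_j(e^{-\xi_it}),\qquad j=j(i),$$
where $\sqrt{\xi_i}$ is a positive zero of the Bessel function of order $\beta_j/2$. The $k$-th such zero is at least $\max\{k,\beta_j/2\}$. Together with Weyl's law on $\Sigma$, this shows that the number of $i$ with $\xi_i\le\xi$ is at most $C\xi^{n/2}$. It also shows that each $C^m$ norm of $\varphi_{j(i)}$ is bounded by a power of $\xi_i$.

For $r^2\le1/\xi_i$ we have $\sum_k(-\xi_i)^kr^{2k}/c_{jk}\ge\frac12$. Therefore $\|\Psi_i\|_{L^2}=1$ implies
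$$b_i^2\le4(\beta_j+2)\,\xi_i^{1+\beta_j/2}.$$
Since $\beta_j\le2\sqrt{\xi_i}$, it follows that
$$|b_i|\,\|\varphi_j\|_{C^m}\le C(m)\exp(\xi_i^{2/3}).$$

For $t\ge\tau/4$, define
$$W=\sum_ia_ib_i\,\mathcal S_{j(i)}\bigl(\chi e^{-\xi_it}\bigr).$$
This agrees with the previous definition on $[\tau/4,\tau/3]$, and it vanishes for $t\ge2\tau/3$. For $t\ge\tau/4$ we have $\xi^ke^{-\xi t}\le k!\,(8/\tau)^ke^{-\xi\tau/8}$, and so by the Leibniz rule
$$\bigl|\partial_t^k(\chi e^{-\xi_it})\bigr|\le e^{-\xi_i\tau/8}(C/\tau)^k(k!)^{3/2}.$$
Finally, $r^{\gamma_j}\le C\Phi$ for $r\le1$, and
$$\sum_i\exp\bigl(\xi_i^{2/3}-\xi_i\tau/8\bigr)\le\exp(C/\tau^2).$$
Hence the series for $W$ converges smoothly away from the vertex, and it satisfies (iii) and (iv). $\square$
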